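\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sB}{\mathsf B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\ev}{^{\mathrm e}}
\newcommand{\eps}{\varepsilon}
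\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=*,itemsep=4pt}

\title[Modified scattering for the cubic Klein--Gordon equation]
{Uniform Sobolev bounds and large-data modified scattering for the
1D defocusing cubic Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71, 35B40, 35P25}
\keywords{1D cubic Klein--Gordon equation, modified scattering, large data,
interaction Morawetz estimate}

\begin{document}
\begin{abstract}
We determine the long-time behavior of large solutions of the
non-integrable equation $u_{tt}-u_{xx}+u+u^3=0$ on the line.  Our first
result needs no localization: every finite-energy solution tends to zero
uniformly, and every solution with data in $H^3\times H^2$ stays bounded
in that space and belongs to $L^6(\R^2)$.  Our second result is modified
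scattering for all real Schwartz data, of any size.  There is a fixed
profile $W$, carrying the whole energy, such that
\[
 u(t,x)\sim\tau^{-1/2}\Re\bigl(W(y)\,
   e^{-\ii\tau-\frac{3\ii}8|W(y)|^2\log\tau}\bigr),
 \qquad t=\tau\cosh y,\quad x=\tau\sinh y,
\]
with an error $O(t^{-\delta})$ in the energy norm.  The proof rests on an
interaction Morawetz estimate for real Klein--Gordon fields and on two
approximate pseudoconformal laws.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the real-valued solutions of the defocusing cubic
Klein--Gordon equation on the line:
\begin{equation}\label{eq:kg}
\begin{cases}
 \partial_t^2u-\partial_x^2u+u+u^3=0,\\
 (u,\partial_tu)(0)=(\varphi_0,\varphi_1),
\end{cases}
\qquad (t,x)\in\R\times\R.
\end{equation}
We ask how they behave as $t\to+\infty$ when the size of the data is not
restricted.  For the cubic Schr\"odinger equation, inverse scattering
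answers the corresponding question.  Equation \eqref{eq:kg} has the same
long-range structure and no scattering transform.  It is therefore a basic
test of whether modified scattering for large data depends on
integrability.

\subsection{The defocusing cubic Klein--Gordon equation}

Put $f(u)=u+u^3$ and $V(u)=\frac12u^2+\frac14u^4$.  Data in $H^1\times L^2$
generate a unique global solution, which conserves the energy
\[
 E=\int_\R\Bigl(\tfrac12u_t^2+\tfrac12u_x^2+V(u)\Bigr)\dd x
\]
and the momentum.  On bounded time intervals the flow is continuous on each
$H^k\times H^{k-1}$, $k\ge1$, and preserves the Schwartz class.  The
equation is not among the integrable Klein--Gordon equations classified in
\cite{ZhiberShabat}.  It has no scaling symmetry, no conserved mass and no
pseudoconformal identity.

For defocusing powers larger than five, Nakanishi proved that all
finite-energy solutions are asymptotically free \cite{Nakanishi}.  For the
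cubic power, free scattering fails, as Glassey showed in 1973
\cite{Glassey}.

\subsection{Long-range scattering}

Inside the forward light cone we use the coordinates
\begin{equation}\label{eq:hyp}
 t=\tau\cosh y,\qquad x=\tau\sinh y.
\end{equation}
If derivatives in $y$ are neglected, $w=\tau^{1/2}u$ behaves like the
oscillator $\ddot w+w+w^3/\tau=0$.  An oscillation of amplitude $|W|$ then
has frequency $1+3|W|^2/(8\tau)$.  For a function $W:\R\to\C$ this suggests
the complex wave
\begin{equation}\label{eq:U}
 U_W(t,x)=\tau^{-1/2}\,W(y)\,
   e^{-\ii\tau-\frac{3\ii}8|W(y)|^2\log\tau}\quad(|x|<t),
 \qquad U_W(t,x)=0\quad(|x|\ge t).
\end{equation}

Delort proved that solutions with small, smooth, compactly supported data
are asymptotic to $\Re U_W$ \cite{Delort}.  Lindblad and Soffer found a
short proof for \eqref{eq:kg} \cite{LindbladSoffer2}, and constructed
solutions with prescribed asymptotics \cite{LindbladSoffer1}.  Compact
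support was relaxed by Hayashi and Naumkin \cite{HayashiNaumkin} and by
Stingo \cite{Stingo}.  To our knowledge, every previous proof of these
asymptotics from initial data requires smallness.

More is known for the defocusing cubic Schr\"odinger equation, because it is
integrable.  Deift and Zhou treated all data in a weighted Sobolev space
\cite{DeiftZhou2003}, as well as small higher-order perturbations of the
equation \cite{DeiftZhou2002}.  Chen \cite{Chen} recently obtained the
asymptotic amplitude of every $L^2$ solution, and showed that a fixed
logarithmic profile can fail to exist for smooth data without a spatial
weight.  The starting point of the present work is the question of how much
of this large-data theory survives when integrability is lost.

For Schr\"odinger equations, methods that avoid inverse scattering give
modified wave operators for large final states
\cite{KawamotoMizutani}, and completeness under a decay hypothesis on the
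solution \cite{GeorgievOzawa}.  For data that are small but not localized,
Ifrim and Tataru conjectured that one-dimensional defocusing cubic flows
have global dispersive solutions.  They proved spacetime $L^6$ bounds for a
class of equations with phase rotation symmetry \cite{IfrimTataru}.

\subsection{Statement of the results}

The first theorem assumes neither smallness nor localization.

\begin{theorem}[Global bounds]\label{thm:bounds}
Let $u$ be a real solution of \eqref{eq:kg}.
\begin{enumerate}
\item If $(\varphi_0,\varphi_1)\in H^1\times L^2$, then
$\|u(t)\|_\infty\to0$ as $|t|\to\infty$.
\item If $(\varphi_0,\varphi_1)\in H^3\times H^2$, then
\[
 \sup_{t\in\R}\bigl(\|u(t)\|_{H^3}+\|u_t(t)\|_{H^2}\bigr)<\infty,
 \qquad
 \iint_{\R^2}(u^6+u_t^6+u_x^6)\dd x\dd t<\infty.
\]
\end{enumerate}
\end{theorem}

The second theorem is our main result.

\begin{theorem}[Modified scattering for large data]\label{thm:main}
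There is an absolute constant $\delta>0$ with the following property.  Let
$\varphi_0,\varphi_1$ be arbitrary real Schwartz functions, and let $u$ solve
\eqref{eq:kg}.  Then there are $W\in L^2(\R)\cap L^6(\R)$ and $C<\infty$ such
that:
\begin{enumerate}
\item For $t\ge1$,
\begin{equation}\label{eq:main}
 \|u-\Re U_W\|_{L^2_x}
 +\Bigl\|u_t-\frac t\tau\Im U_W\Bigr\|_{L^2_x}
 +\Bigl\|u_x+\frac x\tau\Im U_W\Bigr\|_{L^2_x}\le Ct^{-\delta}.
\end{equation}
\item The profile carries all the energy:
\begin{equation}\label{eq:energy-W}
 E=\frac12\int_\R|W(y)|^2\cosh y\dd y.
\end{equation}
\item On the hyperbolas $\tau\ge1$,
\[
 \|u\|_{L^2_y}+\|u\|_{L^6_y}\le C\tau^{-1/2},\qquad
 \|u\|_{L^\infty_y}\le C\tau^{-2/5}.
\]
\end{enumerate}
\end{theorem}

\subsection{Comments on the results}

\noindent\textit{The size of the data.}
Small-data proofs let derivatives of the profile grow like
$\exp(C\int\|u\|_\infty^2\dd t)$.  For large data this is a large power of
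$t$, even if the optimal decay is granted.  No decay rate is known at the
outset, and no scaling reduces the problem to small data.  We therefore
first obtain decay without a rate and then convert it into a power law.

\smallskip
\noindent\textit{The role of integrability.}
Up to terms of degree five, \eqref{eq:kg} is a rescaled sinh-Gordon equation.
Our currents are truncations of the polynomial conservation laws of that
equation \cite{DoddBullough}.  We also use one conserved density of the cubic
Schr\"odinger equation.  These quantities are not conserved by
\eqref{eq:kg}, and the main work is to control their defects.  No spectral
theory is used.

\smallskip
\noindent\textit{What is not proved.}
The convergence in \eqref{eq:main} is in the energy norm.  We reach the linear
decay rate in $L^p_y$ for $2\le p\le6$, but not the pointwise rate
$t^{-1/2}$ known for small data.  For data without localization we prove
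Theorem~\ref{thm:bounds}, but not an asymptotic formula of the kind found in
\cite{Chen}.  The counterexample there suggests that a fixed profile should
not be expected in that class.

\subsection{Strategy of the proof}

Uniform decay follows from a Morawetz multiplier built on a convex function
of $(t,x)$, in the spirit of \cite{Graf,Nakanishi}.  As in
\cite{Visciglia}, failure of decay produces a nonzero limit of translates.
The multiplier gives that limit a spacetime bound, which a version of
Glassey's argument rules out.

The central step is an interaction estimate.  For Schr\"odinger equations one
pairs the mass and momentum currents \cite{CGT,PlanchonVega,IfrimTataru}.
For a real Klein--Gordon field, the pairing of energy and momentum has no
pointwise sign.  We pair the energy current with a current at the $H^3$
level.  Modulo divergences, the quartic part of this pairing is the square of
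a null form, and its sextic part is positive.  The defect of the $H^3$
current contains the same null form and an extra factor of $u$.  It can
therefore be absorbed once $\|u\|_\infty$ is small.

On hyperbolas, the expansion of the geometry damps the $H^3$ energy.  A
second expression for the defect turns this damping into almost optimal decay
in $L^4$.  That decay suffices for a higher pseudoconformal law, analogous
to the law of \cite{GinibreVelo}, which bounds the profile in $L^6$ and has
a finite dissipation integral.  A virial identity bounds the tail of this
integral by its increments.  Widman's hole-filling device \cite{Widman} then
gives a power rate, and the logarithmic phase can be integrated.

Section~\ref{sec:decay} proves uniform decay.  Section~\ref{sec:currents}
introduces the currents, and Section~\ref{sec:interaction} contains the
interaction estimate.  The pseudoconformal laws are in
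Section~\ref{sec:laws}, and Section~\ref{sec:profile} constructs the
profile.  The appendix treats the region outside a hyperbola.

\subsection{Notation}

We write $\|\cdot\|_p$ for the $L^p$ norm in the spatial variable in use,
$\Box=\partial_t^2-\partial_x^2$, and $\langle x\rangle=(1+x^2)^{1/2}$.
Constants $c,C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$,
may depend on the solution unless a restriction is stated.  They never
depend on time.  The symbol $o(1)$ refers to large times.  We assume
throughout that $u\not\equiv0$.

\section{Uniform decay at finite energy}\label{sec:decay}

In this section $u$ is a finite-energy solution, and constants depend only
on $E$.  Set
\[
 \ell=\tfrac12(u_t^2-u_x^2)-V(u),\qquad e=u_t^2-\ell,\qquad j=-u_tu_x.
\]
The identities
\begin{equation}\label{eq:local-laws}
 e_t+j_x=0,\qquad j_t+(u_x^2+\ell)_x=0,\qquad 4\ell=\Box(u^2)+u^4
\end{equation}
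hold for smooth solutions, and in distributions by approximation.

\subsection{A convex multiplier}

Fix a smooth convex function $\Phi$ with $\Phi(s)=|s|$ for $|s|\ge1$ and
$\Phi''(0)>0$.  Given $\beta\in[-1,1]$ and $0<\eps<1$, let
$\beta'=(1-\eps)\beta$ and
\[
 R(t)=(\eps^{-2}+\eps^2t^2)^{1/2},\qquad s=\frac{x-\beta't}{R},\qquad
 \gamma=\beta'+sR',\qquad \phi=R\,\Phi(s).
\]
Then $|R'|\le\eps$, $R''=R^{-3}$ and $\int_\R R^{-3}\dd t=2\eps$.  In
particular $|\gamma|\le1$ where $|s|\le1$.

\begin{lemma}[An almost monotone functional]\label{lem:multiplier}
There is a bounded function $M(t)$ with the following properties.
\begin{enumerate}
\item $M=\int(\phi_te+\phi_xj)\dd x+O(\eps)$.
\item $M'\ge\int\mathcal Q\dd x-CR^{-3}$, where
\[
 \mathcal Q=\frac{\Phi''(s)}R
  \Bigl[(u_x+\gamma u_t)^2+\tfrac14(1-\gamma^2)u^4\Bigr]\ge0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
 \phi_{xx}=\frac{\Phi''}R,\qquad \phi_{tx}=-\gamma\frac{\Phi''}R,\qquad
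 \phi_{tt}=\gamma^2\frac{\Phi''}R+R^{-3}(\Phi-s\Phi').
\]
These functions vanish for $|s|\ge1$.  Hence $\omega=\phi_{xx}-\phi_{tt}$
has derivatives of order $k\le2$ of size $O(R^{-1-k})$.  Put
\[
 M=\int\bigl(\phi_te+\phi_xj-\tfrac12\omega uu_t+\tfrac14\omega_tu^2\bigr)\dd x.
\]
Part (1) follows from $R^{-1}\le\eps$.  By \eqref{eq:local-laws},
\[
 M'=\int\bigl(\phi_{tt}u_t^2-2\phi_{tx}u_tu_x+\phi_{xx}u_x^2
        +\tfrac14\omega u^4+\tfrac14u^2\,\Box\omega\bigr)\dd x,
\]
which gives (2).
\end{proof}

\subsection{Exclusion of a limiting solution}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}(1)]
By time reversal it suffices to consider $t\to+\infty$.  Suppose that
$t_n\to\infty$ and $\inf_n|u(t_n,x_n)|>0$.  By finite speed of propagation
we may assume that $x_n/t_n\to\beta\in[-1,1]$.  Along a subsequence,
$u(t_n+\cdot,x_n+\cdot)$ converges locally uniformly, and weakly in
$H^1_{\rm loc}$, to a nonzero finite-energy solution $u^*$.

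Let $\phi^n=\phi(t-t_n,x-x_n)$, and let $M_n$ be the functional associated
with $\phi^n$.  For fixed $\eps$ and large $n$ we have
$|\phi^n-\phi|\le C\eps t_n$ when $0\le t\le3t_n$.  Moreover,
\[
 M_n-M=\frac{\mathrm d}{\mathrm dt}\int(\phi^n-\phi)e\dd x+O(\eps).
\]
So the means of $M_n-M$ over $[t_n/4,t_n/2]$ and over $[2t_n,3t_n]$ are
$O(\eps)$.  By Lemma~\ref{lem:multiplier}, $M$ has a limit at $+\infty$.
For large $n$, the means of $M_n$ over these two intervals therefore differ
by $O(\eps)$.  Apply Lemma~\ref{lem:multiplier}(2) to $M_n$ and use weak
lower semicontinuity.  For every compact $\mathcal C\subset\R^2$ we get
\[
 \iint_{\mathcal C}\frac{\Phi''(s)}R
  \Bigl[(u^*_x+\gamma u^*_t)^2+\tfrac14(1-\gamma^2)(u^*)^4\Bigr]\dd x\dd t
  \le C\eps.
\]
As $\eps\to0$, we have $\eps R\to1$, $s\to0$ and $\gamma\to\beta$ uniformly
on $\mathcal C$.  Renaming $u^*$ as $u$, we conclude that
\begin{equation}\label{eq:liouville}
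 \iint_{\R^2}\bigl[(u_x+\beta u_t)^2+(1-\beta^2)u^4\bigr]\dd x\dd t<\infty.
\end{equation}

Write $[g]=L^{-1}\int_L^{2L}\!\int g\dd x\dd t$, and let $L\to\infty$.  From
\[
 \frac{\mathrm d}{\mathrm dt}\int uu_t\dd x
 =\int\bigl((1-\beta^2)u_t^2+(u_x+\beta u_t)(\beta u_t-u_x)-uf(u)\bigr)\dd x
\]
and \eqref{eq:liouville} we obtain $[uf(u)]=(1-\beta^2)[u_t^2]+o(1)$.  The
quantity
\[
 E_\beta=\int(e-\beta j)\dd x
 =\int\Bigl(\tfrac12(u_x+\beta u_t)^2+\tfrac12(1-\beta^2)u_t^2+V(u)\Bigr)\dd x
\]
is positive and conserved.  Since $2V\le uf$, it satisfies
$E_\beta\le[uf(u)]+o(1)$.

If $|\beta|=1$, the right side tends to zero.  If $|\beta|<1$, then
$u\in L^4(\R^2)$.  The energy in $|x|\ge2t$ tends to zero, so
Cauchy--Schwarz gives $[u^2]\lesssim\|u\|_{L^4(t\ge L)}^2+o(1)$.  Again
$[uf(u)]\to0$.  Both cases contradict $E_\beta>0$.
\end{proof}

\section{Densities and almost conserved currents}\label{sec:currents}

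We need the same identities on straight time slices and on hyperbolas.  We
compute them once, as identities between polynomials, and then record the
error caused by the geometry.  From now on the data are Schwartz unless
stated otherwise.

\subsection{Two foliations}

In the \emph{flat case} put $\tau=t$, $y=x$, $a=1$ and $h=0$.  In the
\emph{hyperbolic case} use \eqref{eq:hyp} with $\tau\ge1$, and put $a=\tau$
and $h=1/\tau$.  In both cases let
\[
 D=a^{-1}\partial_y,\qquad \mathrm dz=a\dd y,\qquad v=u_\tau+\tfrac12hu,
 \qquad u_k=D^ku,\qquad v_k=D^kv.
\]
Until the end of Section~\ref{sec:laws}, integrals and norms are taken with
respect to $\mathrm dz$.  The equation becomes
\begin{equation}\label{eq:system}
 u_\tau=v-\tfrac12hu,\qquad v_\tau=u_2-f(u)-\tfrac12hv-\tfrac14h^2u.
\end{equation}
On each slice, $u$ and $v$ belong to all Sobolev spaces.  In the hyperbolic
case this follows from Lemma~\ref{lem:exterior} at $\tau=1$, the usual
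Cauchy theory for \eqref{eq:system}, and the energy bound below.

A \emph{density} is a polynomial in the variables $u_k,v_k$, $k\ge0$.  Let
$\sT$ and $\sS$ be the derivations that commute with $D$ and satisfy
\[
 \sT u=v,\qquad \sT v=u_2-f,\qquad \sS u=0,\qquad \sS v=u.
\]
Thus $\sT$ is the flat time derivative.  Let $\Lambda$ multiply a monomial of
degree $d$ containing $k$ derivatives in total by $d/2+k-1$.  Since
$[\partial_\tau,D]=-hD$, every density $P$ satisfies
\begin{equation}\label{eq:evolution}
 \partial_\tau(aP)=a\bigl(\sT P-h\Lambda P-\tfrac14h^2\sS P\bigr).
\end{equation}
We write $P\simeq P'$ if $P-P'=DP''$ for a density $P''$.  This relation is
preserved by $\sT$, $\sS$ and $\Lambda$.  The reflection $y\mapsto-y$ sends
$P$ to a density $\tilde P$, and we put $P\ev=\frac12(P+\tilde P)$.

The energy density $e=\frac12(v^2+u_1^2)+V$ satisfies $\sT e\simeq0$,
$\Lambda e\ge0$ and $|\sS e|\le e$.  As $h^2$ is integrable,
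\[
 E_*=\sup_\tau\int e<\infty.
\]
Two further quantities will be used throughout:
\[
 \eta=\|u\|_\infty,\qquad
 \cN=\int\bigl(u_1^2+v_1^2+u_2^2+v_2^2+u_3^2+u^4+v^4\bigr).
\]
Since $t\ge\tau$, Theorem~\ref{thm:bounds}(1) gives $\eta\to0$ in both cases.

Assign the \emph{size} $0$ to $u$, the size $\frac12$ to $v,u_1$, the size
$\frac32$ to $v_1,u_2$, and the size $\frac52$ to $v_2,u_3$.  The size of a
monomial in these variables is the sum of the sizes of its factors.  A
density is \emph{admissible} if each of its monomials has size at most $5$,
and either has degree at least four or is quadratic with a differentiated
factor.  The operators $\Lambda$ and $\sS$ preserve admissibility.

\begin{lemma}[Bounds for densities]\label{lem:size}
With constants depending only on $E_*$:
\begin{enumerate}
\item A monomial $P$ of degree at least two and size at most $4$ satisfies
$\int|P|\lesssim(1+\cN)^{3/4}$.
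\item An admissible density $P$ satisfies $\int|P|\lesssim\cN^{1/2}+\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
We interpolate between $H^1\times L^2$ and $H^3\times H^2$.  A factor of size
$\sigma>0$ has $L^2$ norm $\lesssim(1+\cN)^{(\sigma-1/2)/4}$.  A factor of
size $\sigma\le\frac32$ has $L^\infty$ norm $\lesssim(1+\cN)^{\sigma/4}$.
Also $\|u\|_2\lesssim1$.  Put the two factors of largest size in $L^2$ and the
others in $L^\infty$.  A monomial of size $\sigma\le5$ then has integral
$\lesssim(1+\cN)^{\max\{1/2,(\sigma-1)/4\}}$.  This proves (1), and (2) for
$\cN\ge1$.

Let $\cN\le1$.  If there is a differentiated factor, place one such factor
among the two in $L^2$; its norm is at most $\cN^{1/2}$.  Otherwise
$|P|\lesssim u^4+v^4$.
\end{proof}

\subsection{The currents}

Let $\partial_\pm=\sT\pm D$, and put
\[
 p=\partial_+u=v+u_1,\qquad p_1=\partial_+p=2Dp-f,\qquad
 p_2=\partial_+p_1=2Dp_1-f'p.
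\]
Then $\tilde p=\partial_-u$, and
\begin{equation}\label{eq:rules}
 \partial_-p=\partial_+\tilde p=-f,\qquad \partial_-p_1=-f'p,\qquad
 \partial_-p_2=-f'p_1-6up^2.
\end{equation}
Define
\begin{align*}
 Q_1&=\tfrac12p^2,& J_1&=V,\\
 Q_3&=\tfrac12p_1^2+\tfrac34p^4,& J_3&=\tfrac12f'p^2,\\
 Q_5&=\tfrac12p_2^2+\tfrac{15}2p^2p_1^2,&
 J_5&=\tfrac12f'p_1^2+6up^2p_1+\bigl(\tfrac{15}4f'-\tfrac32\bigr)p^4,
\end{align*}
and $q_k=Q_k+J_k$.  Note that
$\partial_-Q_k+\partial_+J_k=\sT q_k+D(J_k-Q_k)$.  We also write
\[
 \rho=u^2+v^2,\qquad e_k=\tfrac12(v_k^2+u_k^2+u_{k+1}^2).
\]

\begin{lemma}[Defects and expansions]\label{lem:currents}
The currents have the following properties.
\begin{enumerate}
\item They satisfy $\partial_-Q_1+\partial_+J_1=0$,
$\partial_-Q_3+\partial_+J_3=-3u^3p^3$, and
\begin{equation}\label{eq:defect}
 \partial_-Q_5+\partial_+J_5=\cR:=\tfrac{45}2up^5-15u^3pp_1^2.
\end{equation}
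\item The density $q_5-q_1$ is admissible.  Its nonquadratic monomials have
size at most $4$.
\item We have $q_1\ev=e$ and
\[
 q_3\ev\simeq e+4e_1+\tfrac34\rho^2+\cdots,\qquad
 q_5\ev\simeq e+12e_1+16e_2+\tfrac94\rho^2+\cdots.
\]
The dots stand for quartic monomials with a differentiated factor and for
monomials of degree at least six, all of size at most $4$.
\item The quartic parts of $q_3\ev$ and $q_5\ev$ with exactly two derivatives
are equivalent, respectively, to
\[
 \tfrac{15}2u^2u_1^2+\tfrac92v^2u_1^2,\qquad
 \tfrac{105}2u^2u_1^2+\tfrac{63}2v^2u_1^2+18u^2v_1^2+30v^2v_1^2+24uvu_1v_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:rules}.  For the last identity, add
\begin{align*}
 \partial_-Q_5&=-f'p_1p_2-6up^2p_2-15fpp_1^2-15f'p^3p_1,\\
 \partial_+J_5&=f'p_1p_2+6up^2p_2+15upp_1^2+15f'p^3p_1+\tfrac{45}2up^5.
\end{align*}
Next, $p_1=P_1-u^3$ and $p_2=P_2-3u^2(v+3u_1)$, where
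\[
 P_1=-u+2v_1+2u_2,\qquad P_2=-v-3u_1+4v_2+4u_3.
\]
Up to terms of degree at least six,
\begin{align*}
 q_3&=\tfrac12(P_1^2+p^2)-u^3P_1+\tfrac34p^4+\tfrac32u^2p^2,\\
 q_5&=\tfrac12(P_2^2+P_1^2)-3u^2(v+3u_1)P_2+\tfrac32(5p^2+u^2)P_1^2
       +(6p^2-u^2)uP_1+\tfrac94p^4.
\end{align*}
The omitted terms have size at most $4$.  The undifferentiated quadratic
terms of $q_5$ and $q_1$ agree, which gives (2).  For (3) and (4), keep the
terms with an even number of derivatives and integrate by parts.
\end{proof}

\section{The interaction estimate and uniform Sobolev bounds}
\label{sec:interaction}

\subsection{Positivity modulo divergences}

The estimate is built on the quadratic expressions
\[
 \nu=up_2-pp_1,\qquad m=p^2-up_1,\qquad n=p\tilde p+u^2.
\]
On a linear plane wave, $m$ and $n$ are constant and $\nu$ vanishes.  By
\eqref{eq:rules},
\begin{equation}\label{eq:mn}
 \partial_+m=-\nu,\qquad \partial_-m=-\partial_+n.
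\end{equation}
The quantity to be controlled is $Z=\int\cZ$, where
\[
 \cZ=\bigl(\nu^2+(\partial_+n)^2+p^6+u^2p^2p_1^2+u^4p_1^2\bigr)\ev+u^6.
\]

Using $up_2=\nu+pp_1$, we find
\begin{equation}\label{eq:two-identities}
\begin{aligned}
 \partial_+\bigl(\tfrac12u^4p_1^2\bigr)&=3u^3pp_1^2+u^3p_1\nu,\\
 \partial_+(u^2p^4-u^3p^2p_1)&=2up^5-2u^3pp_1^2-u^2p^2\nu.
\end{aligned}
\end{equation}
Let $X=\frac{45}4(u^2p^4-u^3p^2p_1)+\frac54u^4p_1^2$.  Then the defect
\eqref{eq:defect} satisfies
\begin{equation}\label{eq:defect1}
 \cR-\partial_+X=\nu\bigl(\tfrac{45}4u^2p^2-\tfrac52u^3p_1\bigr)=O(|u|\cZ).
\end{equation}

\begin{proposition}[Interaction estimate]\label{prop:interaction}
There are a functional $I(\tau)$ and positive constants $\eta_0,c,C$,
depending only on $E_*$, with the following properties.
\begin{enumerate}
\item $|I|\le C(\cN^{1/2}+\cN)$.
\item $I'\le-cZ+Ch(\cN^{1/2}+\cN)$ whenever $\eta\le\eta_0$.
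\end{enumerate}
\end{proposition}

\begin{proof}
The functional will be a sum of integrals of admissible densities against
bounded weights, so (1) follows from Lemma~\ref{lem:size}.  The terms with
$\Lambda$ and $\sS$ in \eqref{eq:evolution} then contribute $O(\kappa)$, where
$\kappa=h(\cN^{1/2}+\cN)$.  Assume that $\eta\le1$.

Let $\Gamma(\tau,y)=\int_{-\infty}^yq_1\dd z$.  This weight is bounded,
$D\Gamma=Q_1+J_1$, and $\Gamma_\tau=Q_1-J_1+O(h)$ by \eqref{eq:evolution}.
Use \eqref{eq:defect} and \eqref{eq:defect1}, and integrate by parts:
\begin{equation}\label{eq:pairing}
\begin{aligned}
 \frac{\mathrm d}{\mathrm d\tau}\int\Gamma(q_5-q_1-X)
 &=\int\bigl(-\tfrac12\mathcal P-p^2X+\Gamma(\cR-\partial_+X)\bigr)+O(\kappa)\\
 &=-\frac12\int\mathcal P+O(\eta Z+\kappa).
\end{aligned}
\end{equation}
Here $\mathcal P=4(J_1Q_5-Q_1J_5)$, and we used $|p^2X|\lesssim u^2\cZ$.  Put
\[
 S_1=p^6,\qquad S_2=up^4p_1,\qquad S_3=u^2p^2p_1^2,\qquad S_4=u^3p_1^3.
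\]
Since $u^4p_2^2=u^2(\nu+pp_1)^2$, expanding $\mathcal P$ gives
\[
 \mathcal P=u^2p_2^2-p^2p_1^2-\tfrac92S_1-12S_2+\tfrac{25}2S_3+O(\eta\cZ).
\]
The quartic terms satisfy the exact identity
\begin{equation}\label{eq:square}
 u^2p_2^2-p^2p_1^2=\nu^2+9S_3+S_4+\partial_+(upp_1^2)+\partial_-(pp_1^3).
\end{equation}
The sextic terms are related by
\begin{align*}
 \partial_+(up^5)&=S_1+5S_2,\\
 \partial_+(u^2p^3p_1)&=3S_2+3S_3+up^3\nu,\\
 \partial_+(u^3pp_1^2)&=5S_3+S_4+2u^2pp_1\nu.
\end{align*}
Modulo these derivatives and $O(\eta\cZ)$, we may therefore replace
$S_1,S_2,S_4$ by $5S_3,-S_3,-5S_3$.  The sextic terms add up to
$(-\frac{45}2+12+\frac{43}2-5)S_3=6S_3$, which we rewrite as $S_1+S_3$.  Each
density under $\partial_\pm$ above has size at most $5$.  Hence there is an
admissible density $Y$ such that
\[
 \int\mathcal P=\int\bigl(\sT Y+\nu^2+S_1+S_3\bigr)+O(\eta Z).
\]
Add $\frac12\int Y$ to the functional in \eqref{eq:pairing}.  Then add the
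same expression formed from the reflected solution.  The resulting
functional $I_0$ satisfies
\begin{equation}\label{eq:I0}
 I_0'=-\int(\nu^2+S_1+S_3)\ev+O(\eta Z+\kappa).
\end{equation}

The remaining terms of $\cZ$ are recovered from three identities:
\begin{align*}
 u^6+u^8&=5u^4p\tilde p-\partial_-(u^5p),\\
 u^4p_1^2&=-5u^3p^2p_1-u^3p\nu+\partial_+(u^4pp_1),\\
 (\partial_+n)^2&=\nu\,\partial_-n+\partial_+(m\,\partial_-n)
                  -\partial_-(m\,\partial_+n).
\end{align*}
The last one follows from \eqref{eq:mn}.  All densities under $\partial_\pm$
are again admissible.  Apply Young's inequality and discard these
derivatives.  The first identity bounds $u^6$ by $CS_1\ev$.  The second
bounds $u^4p_1^2$ by $C(\nu^2+S_1+S_3+u^6)$.  The third, added to its
reflection, bounds $((\partial_+n)^2)\ev$ by $C(\nu^2)\ev$.  Thus
\[
 Z\le C\int(\nu^2+S_1+S_3)\ev+\int\sT Y'
\]
for an admissible $Y'$.  By \eqref{eq:I0}, the functional
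$I=I_0-C^{-1}\int Y'$ satisfies (2) if $\eta_0$ is small enough.
\end{proof}

\subsection{The uniform bound}

\begin{proposition}[Boundedness on both foliations]\label{prop:bounded}
The following hold.
\begin{enumerate}
\item In the flat case, suppose that $\eta\le\eta_1$ on $[t_1,t_2]$, where
$\eta_1>0$ depends only on $E$.  Then
\[
 \sup_{[t_1,t_2]}\cN+\int_{t_1}^{t_2}Z\dd t\le C(E)\bigl(1+\cN(t_1)\bigr).
\]
\item In the hyperbolic case $\cN$ is bounded.  Moreover $u,v,u_1,v_1,u_2$ tend
to zero uniformly as $\tau\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k=(q_5-q_1-X)\ev$.  By Lemma~\ref{lem:currents} and
Lemma~\ref{lem:size}(1), both $\int k$ and $\int\Lambda k$ lie between
$c\cN-C$ and $C\cN+C$.  Set $F=\int k+\eps I$ with $\eps$ small, so that $F$
obeys bounds of the same form.  By \eqref{eq:evolution}, \eqref{eq:defect1}
and Proposition~\ref{prop:interaction},
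\[
 F'\le(C\eta-c\eps)Z-h(c\cN-C)+C(\eps h+h^2)(1+\cN)
 \qquad(\eta\le\eta_0).
\]
For $h=0$ this gives (1).  For $h=1/\tau$, small $\eps$ and large $\tau$, it
gives $\tau F'\le-cF+C$.  Hence $F$ and $\cN$ are bounded.

It follows that $u_{\tau\tau}=u_2-f-hu_\tau$ is uniformly bounded.  Since
$\eta\to0$, interpolation in $\tau$ gives $\|v\|_\infty\to0$.  Interpolation
with the $H^3\times H^2$ bound then handles $u_1$, $v_1$ and $u_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}(2)]
The constants above are uniform when the energy is bounded.  Choose $t_1$ so
that $\|u(t)\|_\infty\le\eta_1/2$ for $t\ge t_1$.  Approximate the data at
$t_1$ in $H^3\times H^2$ by Schwartz data.  On any fixed $[t_1,t_2]$,
Proposition~\ref{prop:bounded}(1) applies to all sufficiently close
approximations, and its conclusion passes to the limit.  Since
$u^6+u_t^6+u_x^6\lesssim\cZ$, it remains to let $t_2\to\infty$ and to reverse
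time.
\end{proof}

\section{Two pseudoconformal laws}\label{sec:laws}

From here on we work in the hyperbolic case, with $\tau$ large.

\subsection{The first law}

We want $\cN$ to decay almost like $1/\tau$.  The interaction functional may
be as large as $\cN^{1/2}$, so it can only be added to the square root of a
modified energy.  This requires a bound $o(\cN^{1/2})Z$ for the defect,
which \eqref{eq:defect1} does not provide.

\begin{lemma}[A second form of the defect]\label{lem:defect2}
There is a homogeneous sextic polynomial $X'$ in $u,p,\tilde p,p_1$ such that
\[
 \Bigl|\int(\cR-\sT X')\Bigr|\lesssim\eta^{1/2}\cN^{1/2}Z.
\]
\end{lemma}

\begin{proof}
Write $P\approx P'$ if $P-P'=\partial_+X_1+\partial_-X_2+O(u^2\cZ)$, where
$X_1,X_2$ are homogeneous sextic polynomials in $u,p,\tilde p,p_1$.  Since
$\partial_-p^6=-6up^5-6u^3p^5$, we have $up^5\approx0$.  With
$R_0=u^3pp_1^2$, formulas \eqref{eq:defect} and \eqref{eq:two-identities}
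give
\begin{equation}\label{eq:R0}
 \cR\approx-15R_0,\qquad u^3p_1\nu\approx-3R_0,\qquad u^2p^2\nu\approx-2R_0.
\end{equation}
Next we use $\nu=-\partial_+m$:
\begin{align*}
 \nu(u^4-4u^2p\tilde p)&\approx m\,\partial_+(u^4-4u^2p\tilde p)\\
 &\approx8u^3p^3-8u^4pp_1-8up^4\tilde p+4u^2p^2p_1\tilde p+4u^3p_1^2\tilde p.
\end{align*}
Expanding $\partial_+(u^4p^2)$, $\partial_-(u^2p^4)$,
$\partial_+(u^2p^3\tilde p)$ and $\partial_-(u^4p_1^2)$ in turn yields
\[
 u^4pp_1\approx-2u^3p^3,\qquad up^4\tilde p\approx2u^3p^3,\qquad
 u^2p^2p_1\tilde p\approx-u^3p^3,\qquad u^3p_1^2\tilde p\approx-u^3p^3.
\]
As $8+16-16-4-4=0$, we obtain $\nu(u^4-4u^2p\tilde p)\approx0$.  Together with
\eqref{eq:R0} this gives
\[
 \nu u^2\bigl[u(p_1+u)+4p(p-\tilde p)\bigr]\approx-11R_0.
\]
Now $p_1+u=2Dp-u^3$ and $p-\tilde p=2u_1$.  Therefore
\begin{equation}\label{eq:defect2}
 \cR\approx\tfrac{30}{11}\,\nu\,\bigl(u^3Dp+4u^2pu_1\bigr).
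\end{equation}

Let $\mu$ be the supremum of the integrals of $u^2+v^2+u_1^2$ over intervals
of unit length in $z$.  Then $\eta^2\lesssim\mu$.  Summation over unit
intervals gives
\begin{equation}\label{eq:cubic-factor}
 \|u^3Dp\|_2+\|u^2pu_1\|_2
 \lesssim\eta^3\|Dp\|_2+\eta^2\mu^{1/2}\|u_1\|_{H^1}
 \lesssim\eta^{1/2}\mu^{5/4}\cN^{1/2}.
\end{equation}
We claim that $\mu^{5/2}\lesssim Z$.  Observe that
\[
 m\ev=v^2+3u_1^2+u^2+u^4-D^2(u^2).
\]
Let $\chi(z)=\operatorname{sech}(z/2)$, so that $|\chi''|\le\chi/4$.  The
function $g=\chi*m\ev$ is then pointwise comparable to
$\chi*(u^2+v^2+u_1^2)$.  Hence $\mu\lesssim\|g\|_\infty$ and
$\|g\|_3^3\lesssim Z$.  By \eqref{eq:mn} we have $2Dm=\partial_+n-\nu$, so
$\|Dg\|_2^2\lesssim Z$.  The claim follows from
$\|g\|_\infty^{5/2}\lesssim\|g\|_3^{3/2}\|Dg\|_2$.

By \eqref{eq:cubic-factor} and $\|\nu\|_2^2\lesssim Z$, the right side of
\eqref{eq:defect2} has integral $O(\eta^{1/2}\cN^{1/2}Z)$.  The terms
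$O(u^2\cZ)$ obey the same bound, because
$\eta^3\lesssim\|u\|_4^2\|u_1\|_2\lesssim\cN$.
\end{proof}

\begin{proposition}[First law]\label{prop:first}
For every $\eps>0$ we have $\cN\lesssim_\eps\tau^{-1+\eps}$.
\end{proposition}

\begin{proof}
Let $k=(q_5-q_1-X')\ev$ and $k_0=12e_1+16e_2+\frac94\rho^2$.  Then
$\int k_0\sim\cN$ and $\Lambda k_0\ge k_0$.  By Lemma~\ref{lem:currents}(3),
$k-k_0$ is equivalent to a sum of quartic monomials with a differentiated
factor and monomials of degree at least six.  Each contains at most one
factor $v_2$ or $u_3$.  By Proposition~\ref{prop:bounded}(2) and Young's
inequality, each has $L^1$ norm $o(\cN)$.

Thus $K=\int k\sim\cN$ and $\int\Lambda k\ge(1-o(1))K$.  Formula
\eqref{eq:evolution} and Lemma~\ref{lem:defect2} yield
\[
 K'\le-\frac{1-o(1)}\tau K+C\eta^{1/2}K^{1/2}Z.
\]
Since $\cN$ is bounded, $|I|\lesssim K^{1/2}$.  For small $\eps$, the function
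$F=K^{1/2}+\eps I$ is therefore comparable to $\cN^{1/2}$.  By
Proposition~\ref{prop:interaction},
\[
 F'\le-\frac{\frac12-C\eps-o(1)}\tau F+(C\eta^{1/2}-c\eps)Z.
\]
The last term is nonpositive for large $\tau$.  Integrate, and rename $\eps$.
\end{proof}

\subsection{The second law}

Put $\psi=u+\ii v$ and $\psi_k=D^k\psi$, so that $\rho=|\psi|^2$.  The
\emph{weight} of a monomial is its degree plus its number of derivatives.
Write $\sT=\sT_0+\sT_2$, where
\[
 \sT_0\psi=-\ii\psi,\qquad \sT_2\psi=\ii(u_2-u^3).
\]
The rotation $\sT_0$ preserves weight, and $\sT_2$ raises it by two.  The
average of $\sT_2$ over rotations is the Schr\"odinger flow
$\ii\psi_t=-\frac12\psi_2+\frac38\rho\psi$.  That flow has the classical
conserved density
\[
 H^{(6)}=|\psi_2|^2+\tfrac94\rho|\psi_1|^2+\tfrac38(D\rho)^2+\tfrac9{32}\rho^3.
\]
This is the Hamiltonian $H_4$ listed in \cite[\S1.1]{KochTataru}, with the
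sign and size of the coupling adjusted.

Call a density \emph{reduced} if it is a polynomial in the real and imaginary
parts of $\psi,\psi_1,\psi_2$ that is at most quadratic in $\psi_2$.

\begin{lemma}[A modified energy of weight six]\label{lem:H}
There is a density $H$ with the following properties.
\begin{enumerate}
\item $H=H^{(6)}+u_3^2+H'$, where $H'$ is reduced and its monomials have
weight at least $8$.
\item $\sT H\simeq H''$, where $H''$ is reduced and its monomials have degree
at least $6$ and weight at least $10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\frac18(q_5\ev-3q_3\ev+2e)$, and let $G_4$ be its quartic part.  All
weights that occur are even.  By Lemma~\ref{lem:currents}(3), the quadratic
part is equivalent to $2e_2=|\psi_2|^2+u_3^2$, and $G_4$ has no terms of
weight four.  By Lemma~\ref{lem:currents}(4), its part of weight six is
equivalent to
\[
 \tfrac18\bigl(18\rho|\psi_1|^2+12(uu_1+vv_1)^2\bigr)
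 =\tfrac94\rho|\psi_1|^2+\tfrac38(D\rho)^2.
\]
We replace it by this expression.  In the other terms, $v_2$ and $u_3$ occur
only through $u^2(v+3u_1)P_2$.  After an integration by parts, $G_4$ is thus
a polynomial in $u,v,u_1,v_1,u_2$, at most quadratic in $u_2$.

Let $G=2e_2+G_4+\frac9{32}\rho^3$.  The defects in
Lemma~\ref{lem:currents}(1) have degree at least six.  So the quadratic and
quartic parts of $\sT G$ are equivalent to zero, and
\[
 \sT G\simeq\sT_cG_4+\tfrac{27}{16}\rho^2v(u_2-u^3),
\]
where $\sT_c$ is the cubic part of $\sT$, with $\sT_cu=0$ and $\sT_cv=-u^3$.
The right side is reduced, with degree at least $6$ and weight at least $8$.

Its part of weight $8$ consists of the terms of degree at least six in
$\sT_2H^{(6)}$.  The rotation average of this part is equivalent to zero,
because $H^{(6)}$ is rotation invariant and conserved by the averaged flow.
This part has at most two derivatives, so we may integrate by parts to remove
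$\psi_2$, and then subtract the average.  What remains is a sum of monomials
in $\psi,\psi_1$ and their conjugates, on each of which $\sT_0$ has a nonzero
eigenvalue.  It therefore equals $-\sT_0G'$, where $G'$ is a real density in
the same variables, of weight $8$ and degree at least $6$.

Take $H=G+G'$.  The new error $\sT_2G'$ has weight $10$.  Its monomials
containing $u_3$ have exactly one other differentiated factor, of first
order.  One integration by parts makes them reduced.
\end{proof}

Define the profile and the two quantities in the second law by
\[
 A=\tau^{1/2}e^{\ii\tau}\psi,\qquad \cE=\tau^2\int H,\qquad
 \cD=\tau^2\int\bigl(|\psi_2|^2+\rho|\psi_1|^2+u_3^2\bigr).
\]
With $w=\tau^{1/2}u=\Re(e^{-\ii\tau}A)$, we have
\begin{equation}\label{eq:D}
 \cD=\int\bigl(\tau^{-2}|A_{yy}|^2+\tau^{-1}|A|^2|A_y|^2
        +\tau^{-4}w_{yyy}^2\bigr)\dd y.
\end{equation}

\begin{proposition}[Second law]\label{prop:second}
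Let $\delta_0=1/24$.
\begin{enumerate}
\item The function $\cE$ has a finite limit $\cE_\infty$, and
\[
 \cD-C\tau^{-\delta_0}\le\cE-\frac9{32}\int|A|^6\dd y
                      \le4\cD+C\tau^{-\delta_0}.
\]
\item The tail of the dissipation satisfies
\[
 \Theta(\tau):=\int_\tau^\infty\cD(s)\frac{\mathrm ds}s
      \le\tfrac12\bigl(\cE(\tau)-\cE_\infty\bigr)+C\tau^{-\delta_0}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cH=\int(|\psi_2|^2+\rho|\psi_1|^2+u_3^2+\rho^3)$.  An integration by
parts gives
\begin{equation}\label{eq:L3}
 \int|\psi_1|^3\le2\int|\psi||\psi_1||\psi_2|\le\tau^{-2}\cD\le\cH.
\end{equation}
We also have $\|\psi\|_\infty\lesssim\cN^{1/3}$ and
$\|\psi_1\|_\infty^{1/2}\lesssim\cN^{1/4}$.

In a reduced monomial of weight $\sigma\ge6$, estimate $\sigma-6$ factors of
the form $|\psi|$ or $|\psi_1|^{1/2}$ in $L^\infty$.  The rest is at most
$|\psi|^6+|\psi_1|^3+|\psi_2|^2$.  Thus each monomial of $H'$ has $L^1$ norm
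$O(\cN^{1/2}\cH)$.  A monomial of $H''$ either has weight at least $12$ or
has an undifferentiated factor.  In both cases its $L^1$ norm is
$O(\cN^{1/3+3/4}\cH)$.  By Proposition~\ref{prop:first},
$\cN^{13/12}\lesssim\tau^{-1-\delta_0}$.

In particular $\cE\sim\tau^2\cH$ for large $\tau$.  Since
\[
 (\Lambda-2)\bigl(H^{(6)}+u_3^2\bigr)
   =2|\psi_2|^2+\tfrac94\rho|\psi_1|^2+\tfrac38(D\rho)^2+4u_3^2,
\]
formula \eqref{eq:evolution} gives
\[
 \tau\cE'\le-2\cD+C\tau^{-\delta_0}\cE.
\]
By Gronwall's inequality $\cE$ is bounded and converges, and integration gives
(2).  The inequalities in (1) follow from the bound on $H'$ and from
$(D\rho)^2\le4\rho|\psi_1|^2$.
\end{proof}

\section{Construction of the asymptotic profile}\label{sec:profile}

In this section, spatial integrals and norms refer to $\mathrm dy$ unless
$x$ is displayed, and a dot denotes $\partial_\tau$.  We have
$A=e^{\ii\tau}(w+\ii\dot w)$ and
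\begin{equation}\label{eq:w}
 \ddot w+w=g,\qquad \dot A=\ii e^{\ii\tau}g,\qquad
 g=\frac{w_{yy}}{\tau^2}-\frac{w^3}\tau-\frac w{4\tau^2}.
\end{equation}
The energy bound, Proposition~\ref{prop:second} and \eqref{eq:L3} give
\begin{equation}\label{eq:bounds}
 \|A\|_2+\|A\|_6+\cD\lesssim1,\qquad \|A_y\|_3^3\le\tau^{3/2}\cD,
 \qquad\|g\|_2\lesssim\tau^{-1}.
\end{equation}
From $\|A\|_\infty^5\lesssim\|A\|_6^3\|AA_y\|_2$ and
$\|A_y\|_\infty^{5/2}\lesssim\|A_y\|_3^{3/2}\|A_{yy}\|_2$ we obtain
\begin{equation}\label{eq:sup}
 \|A\|_\infty\lesssim\tau^{1/10},\qquad\|A_y\|_\infty\lesssim\tau^{7/10}.
\end{equation}
These bounds already prove Theorem~\ref{thm:main}(3).

\subsection{The limiting amplitude}

To obtain a fixed logarithmic phase, the convergence of $r=|A|^2$ must be
integrable against $\mathrm d\tau/\tau$.  Finiteness of $\Theta$ does not give
this, so we need a rate.

\begin{proposition}[Convergence of the amplitude]\label{prop:amplitude}
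There are a nonnegative $r_\infty\in L^3$ and an absolute constant
$\delta_1>0$ such that
\[
 \int_\tau^\infty(\cD+\Delta)\frac{\mathrm ds}s\lesssim\tau^{-\delta_1},
 \qquad\text{where}\quad\Delta=\int(r-r_\infty)^2(2r+r_\infty).
\]
\end{proposition}

\begin{proof}
In this proof $C_0$ denotes absolute constants.

\smallskip
\noindent\textit{The weak limit.}
By \eqref{eq:w},
\[
 \partial_\tau\Bigl(r+\frac{w_y^2}{\tau^2}+\frac{w^4}{2\tau}\Bigr)
 =\frac2{\tau^2}\partial_y(\dot ww_y)
  -\frac{2w_y^2}{\tau^3}-\frac{w^4+w\dot w}{2\tau^2}.
\]
By \eqref{eq:bounds} and \eqref{eq:sup}, $\|w_y^2\|_3\lesssim\tau^{6/5}$ and
$\|w^4\|_3\lesssim\tau^{1/5}$.  So the last two terms are $O(\tau^{-9/5})$ in
$L^3$.  Define
\[
 \xi(\tau)=-2\int_\tau^\infty\dot ww_y\,\frac{\mathrm ds}{s^2}.
\]
By \eqref{eq:D} and Cauchy--Schwarz, $\|\xi\|_2\le2\tau^{-1/2}\Theta^{1/2}$.
Hence $r$ converges in distributions.  Being bounded in $L^3$, it converges
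weakly there to some $r_\infty\ge0$, and
\begin{equation}\label{eq:xi}
 \xi_y=r-r_\infty+O_{L^3}(\tau^{-4/5}).
\end{equation}
Weak lower semicontinuity gives $\cE_\infty\ge\frac9{32}\int r_\infty^3$.
Combine Proposition~\ref{prop:second} with the identity
\[
 r^3-r_\infty^3=3r^2(r-r_\infty)-(r-r_\infty)^2(2r+r_\infty).
\]
This yields
\begin{equation}\label{eq:convexity}
 \Theta+\Delta\le3\int r^2(r-r_\infty)+C_0\cD+C\tau^{-\delta_0}.
\end{equation}

\smallskip
\noindent\textit{A virial identity.}
We estimate the integral in \eqref{eq:convexity} by testing the momentum
equation against $\xi$.  The current $j=\frac12(\dot ww_y-w\dot w_y)$
satisfies $|j|\le|A||A_y|$.  By \eqref{eq:w},
\[
 \tau\,\partial_\tau j=\partial_y\Pi,\qquad
 \Pi=\frac{w^4}4+\frac{w_y^2-ww_{yy}}{2\tau}.
\]
Thus $\mathcal V=\int j\xi$ obeys $|\mathcal V|\le2(\cD\Theta)^{1/2}$, so
$\mathcal V\to0$, and
\[
 \tau\dot{\mathcal V}=-\int\Pi\xi_y+\frac2\tau\int j\dot ww_y
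                    \le-\int\Pi\xi_y+2\cD.
\]
By \eqref{eq:bounds}, $\Pi$ is bounded in $L^{3/2}$.  So \eqref{eq:xi} lets us
replace $\xi_y$ by $r-r_\infty$ with an error $O(\tau^{-4/5})$.  The quantity
$\Delta$ dominates both $\int|r-r_\infty|^3$ and $\int r(r-r_\infty)^2$.
H\"older's inequality therefore gives
\[
 \frac1\tau\int|r-r_\infty|\bigl(w_y^2+|ww_{yy}|\bigr)
 \le\Delta^{1/3}\cD^{2/3}+\Delta^{1/2}\cD^{1/2}\le\frac{\Delta}{32}+C_0\cD.
\]
Write $w^4=\frac38r^2+\sum_{l=\pm2,\pm4}e^{\ii l\tau}B_l(A)$, where the $B_l$
are quartic in $A,\bar A$.  Put $b_l=\int(r-r_\infty)B_l(A)$.  We have shown
that
\begin{equation}\label{eq:virial}
 3\int r^2(r-r_\infty)\le-32\tau\dot{\mathcal V}
   -8\sum_le^{\ii l\tau}b_l+\tfrac12\Delta+C_0\cD+C\tau^{-4/5}.
\end{equation}
The functions $b_l$ are bounded, and
\[
 |\dot b_l|\lesssim\|r+r_\infty\|_3\|A\|_6\|A\|_\infty^2\|g\|_2
           \lesssim\tau^{-4/5}.
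\]
An integration by parts gives
$\int_\tau^{\tau'}e^{\ii ls}b_l\,\mathrm ds/s=O(\tau^{-4/5})$, uniformly in
$\tau'>\tau$.

\smallskip
\noindent\textit{Iteration.}
Insert \eqref{eq:virial} into \eqref{eq:convexity}, absorb $\frac12\Delta$,
and integrate against $\mathrm ds/s$.  The result is
\[
 \Omega(\tau):=\int_\tau^\infty(\Theta+\Delta)\frac{\mathrm ds}s
   \le C_0\bigl(\Theta(\tau)+\cD(\tau)\bigr)+C\tau^{-\delta_0}.
\]
Average this over $\tau\in[2L,4L]$ with respect to $\mathrm d\tau/\tau$.
Since $\Omega$ and $\Theta$ are nonincreasing,
\[
 \Omega(4L)\le C_0\Theta(2L)+CL^{-\delta_0}
 \le C_0\bigl(\Omega(L)-\Omega(4L)\bigr)+CL^{-\delta_0}.
\]
Thus $\Omega(4L)\le\theta\,\Omega(L)+CL^{-\delta_0}$ with an absolute
$\theta<1$.  Iterating gives $\Omega(\tau)\lesssim\tau^{-\delta_1}$.  Finally,
$\Theta(2\tau)\log2\le\Omega(\tau)$.
\end{proof}

\subsection{The logarithmic phase}

A time slice meets a whole range of hyperbolas.  We therefore prove
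convergence with the supremum in $\tau$ inside the norm.

\begin{proposition}[Convergence of the profile]\label{prop:profile}
Let $\delta_2=\min\{\delta_1/2,1/4\}$.  There is $W\in L^2\cap L^6$, with
$|W|^2=r_\infty$, such that for $\tau\ge1$:
\begin{enumerate}
\item $\displaystyle
 \Bigl\|\sup_{s\ge\tau}\bigl|A(s)-We^{-\frac{3\ii}8|W|^2\log s}\bigr|\Bigr\|_2
 \lesssim\tau^{-\delta_2}$.
\item $\displaystyle
 \Bigl\|\sup_{s\ge\tau}s^{-1}|A_y(s)|\Bigr\|_2\lesssim\tau^{-1/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
On bounded intervals of $s$, the suprema are controlled by
$\dot A,\dot A_y\in L^2$.  So we may assume that $\tau$ is large.  Write
\[
 e^{\ii\tau}w^3=\tfrac38rA+\sum_{l\in\{-2,2,4\}}e^{\ii l\tau}N_l(A),
\]
where the $N_l$ are cubic in $A,\bar A$, and set
\[
 A^\sharp=e^{\frac{3\ii}8r_\infty\log\tau}
   \Bigl(A+\sum_l\frac{e^{\ii l\tau}}{l\tau}N_l(A)\Bigr).
\]
The added terms cancel the oscillating cubic terms in \eqref{eq:w}.  Hence
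\[
 |\partial_\tau A^\sharp|\lesssim\frac{|r-r_\infty||A|+|A|^2|g|}\tau
   +\frac{|w_{yy}|+|A|+(1+r_\infty)|A|^3}{\tau^2}.
\]
By \eqref{eq:bounds} and \eqref{eq:sup},
\[
 \|\partial_\tau A^\sharp\|_2
   \lesssim\tau^{-1}(\Delta+\cD)^{1/2}+\tau^{-9/5}.
\]
Proposition~\ref{prop:amplitude} and Cauchy--Schwarz on dyadic intervals
give $\int_\tau^\infty\|\partial_sA^\sharp\|_2\dd s\lesssim\tau^{-\delta_2}$.
So $A^\sharp$ has a limit $W$ in $L^2$, and
$\|\sup_{s\ge\tau}|A^\sharp(s)-W|\|_2\lesssim\tau^{-\delta_2}$.

By \eqref{eq:sup}, the added terms are pointwise $O(\tau^{-4/5}|A|)$, and
hence $O(\tau^{-4/5}|A^\sharp|)$.  They may therefore be dropped.  In
particular $r\to|W|^2$ in $L^1$, so $|W|^2=r_\infty$.  This proves (1).

For (2), \eqref{eq:D} and \eqref{eq:bounds} give
$\|A_y\|_2^2\le\|A\|_2\|A_{yy}\|_2\lesssim\tau$.  Using also \eqref{eq:sup},
we get $\|g_y\|_2\lesssim1$.  Since
$\partial_s(s^{-2}|A_y|^2)\le2s^{-2}|A_y||g_y|$, we conclude that
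\[
 \int\sup_{s\ge\tau}s^{-2}|A_y(s)|^2\dd y
 \lesssim\tau^{-1}+\int_\tau^\infty s^{-3/2}\dd s.\qedhere
\]
\end{proof}

\subsection{Passage to time slices}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (3) was proved above.  Fix $t\ge2$ and $Y\ge1$ with $e^Y\le\sqrt t$.
Inside the cone, $x=t\tanh y$ and $\tau=t/\cosh y$ on the slice.  So any
function $G$ satisfies
\begin{equation}\label{eq:slice}
 \int|\tau^{-1/2}G|^2\dd x=\int|G|^2\frac{\mathrm dy}{\cosh y}.
\end{equation}
We also have
\[
 u_t=u_\tau\cosh y-u_1\sinh y,\qquad u_x=-u_\tau\sinh y+u_1\cosh y,
 \qquad u_\tau=v-\frac u{2\tau}.
\]

\smallskip
\noindent\textit{The inner region.}
If $|y|\le Y$, then $\tau\ge\sqrt t$.  By Proposition~\ref{prop:profile} and
\eqref{eq:slice}, the squares of the three norms in \eqref{eq:main},
restricted to $|x|\le t\tanh Y$, are
\begin{equation}\label{eq:inner}
 O(e^Yt^{-\delta_2}).
\end{equation}

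\smallskip
\noindent\textit{The outer region.}
Let $\Sigma=\{|x|>t\tanh Y\}$.  By Proposition~\ref{prop:profile},
$\sup_{s\ge1}|A(s)|\in L^2$.  So by \eqref{eq:slice}, the integral of
$u^2+u_\tau^2$ over the part of $\Sigma$ where $\tau\ge1$ is $O(e^{-Y})$.
Lemma~\ref{lem:exterior}(2) controls $u$ on the rest of $\Sigma$, and we get
$\|u\|_{L^2(\Sigma)}^2\lesssim e^{-Y}$.  Interpolation on each half-line and
Theorem~\ref{thm:bounds}(2) give
\[
 \|u_x\|_{L^2(\Sigma)}^2\lesssim\|u\|_{L^2(\Sigma)}\|u_{xx}\|_{L^2_x}
                        \lesssim e^{-Y/2}.
\]
Where $\tau\ge1$, the identity $u_\tau=u_t\cosh y+u_x\sinh y$ gives
$|u_t|\le|u_\tau|+|u_x|$.  On the rest of $\Sigma$ we have
$|u_t|\lesssim|u_x|+t^{-1}|tu_x+xu_t|$, and Lemma~\ref{lem:exterior}(2)
applies again.  Altogether,
\begin{equation}\label{eq:outer}
 \int_\Sigma(u^2+u_t^2+u_x^2)\dd x\lesssim e^{-Y/2}.
\end{equation}

\smallskip
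\noindent\textit{The energy.}
Keep $Y$ fixed and let $t\to\infty$.  Then $\int u^4\dd x\to0$.  By
\eqref{eq:inner}, the energy in the inner region equals
\[
 \frac12\int_{|y|\le Y}
  \bigl[(\Re U_W)^2+(\cosh^2y+\sinh^2y)(\Im U_W)^2\bigr]\dd x+o(1).
\]
Average over $t\in[L,2L]$ and let $L\to\infty$.  For each $y$, the averages of
$\tau(\Re U_W)^2$ and $\tau(\Im U_W)^2$ tend to $|W(y)|^2/2$.  Dominated
convergence, \eqref{eq:slice} and \eqref{eq:outer} yield
\[
 0\le E-\frac12\int_{-Y}^Y|W|^2\cosh y\dd y\lesssim e^{-Y/2}.
\]
This proves \eqref{eq:energy-W}.  It also shows that
\[
 \int_\Sigma\Bigl|\frac t\tau U_W\Bigr|^2\dd x
   =\int_{|y|>Y}|W|^2\cosh y\dd y\lesssim e^{-Y/2}.
\]
The square of the left side of \eqref{eq:main} is therefore
$O(e^Yt^{-\delta_2}+e^{-Y/2})$.  For large $t$, choose $e^Y=t^{\delta_2/2}$.
This gives \eqref{eq:main} with $\delta=\delta_2/8$.  For bounded $t$, the
estimate follows from \eqref{eq:energy-W}.
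\end{proof}

\appendix
\section{The region outside a hyperbola}

The following lemma transfers Schwartz data to the hyperbola $\tau=1$.  It
uses Klainerman's vector fields \cite{Klainerman} and a weighted energy
estimate, and it needs no smallness.  Let $\sB=t\partial_x+x\partial_t$, which
equals $\partial_y$ inside the cone.  For $t\ge0$ let
$\cO_t=\{x:\langle x\rangle\ge t\}$.

\begin{lemma}[Exterior bounds]\label{lem:exterior}
A solution with Schwartz data has the following properties.
\begin{enumerate}
\item On $\tau=1$, the functions $u$ and $u_\tau$ belong to $H^k(\mathrm dy)$
for every $k$.
\item $\int_{\cO_t}\bigl(t\,u^2+(\sB u)^2\bigr)\dd x\lesssim1$ for $t\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varpi=1+\langle x\rangle-t$.  For a function $\zeta$ put
\[
 N_\zeta(t)=\int_{\cO_t}\varpi(\zeta_t^2+\zeta_x^2+\zeta^2)\dd x,\qquad
 L_\zeta(t)=\int_{\cO_t}\zeta^2\dd x.
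\]
Suppose that $\Box\zeta+\zeta=G$.  Multiply by $2\varpi\zeta_t$ and use
$\varpi_t=-1$, $|\varpi_x|\le1$.  This gives
\begin{equation}\label{eq:exterior}
 N_\zeta(t)+\int_0^tL_\zeta\dd s
 +\int_{\langle x\rangle\le t}\zeta(\langle x\rangle,x)^2\dd x
 \le N_\zeta(0)+2\int_0^t\!\int_{\cO_s}\varpi|G\zeta_t|\dd x\dd s.
\end{equation}
Since $\varpi$ increases with $|x|$, integrating $\partial_x\zeta^2$ outward
also gives
\begin{equation}\label{eq:exterior-sup}
 \sup_{\cO_t}\varpi\zeta^4\le4N_\zeta L_\zeta.
\end{equation}

We claim that the left side of \eqref{eq:exterior} is bounded whenever $\zeta$
is a word in $\partial_t,\partial_x,\sB$ applied to $u$.  For $\zeta=u$, this
follows from the same computation with the nonlinear energy.  For a longer
word, $G$ is a sum of products $\zeta_1\zeta_2\zeta_3$.  Here
$\zeta_1,\zeta_2$ come from shorter words, and $\zeta_3$ either comes from a
shorter word or equals $\zeta$.  We have
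\[
 \varpi|\zeta_1\zeta_2\zeta_3\zeta_t|
 \le\eps\zeta_3^2+C_\eps\,\varpi(\zeta_1^4+\zeta_2^4)\,\varpi\zeta_t^2.
\]
By induction and \eqref{eq:exterior-sup}, the function
$\sup_{\cO_t}\varpi(\zeta_1^4+\zeta_2^4)$ is integrable in $t$.  The term
$\eps\zeta_3^2$ is either integrable or can be absorbed.  Gronwall's
inequality proves the claim.

On $\tau=1$ we have $\mathrm dx=\cosh y\dd y$ and
$u_\tau=(u_t+u_y\sinh y)/\cosh y$.  So (1) follows from the claim, as does
the bound for $\sB u$ in (2).  Finally, $\sB$ is divergence free and tangent
to the hyperbola.  For $t\ge2$ this gives
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\int_{\cO_t}|x|u^2\dd x\Bigr|
 \le2\int_{\cO_t}|u\,\sB u|\dd x\le L_u+L_{\sB u}.
\]
The right side is integrable, and $|x|\ge t/2$ on $\cO_t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Chen}
X. Chen, \textit{Failure of fixed-profile modified scattering and generalized
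modified scattering for the 1D defocusing cubic NLS}, preprint (2026),
arXiv:2608.02534.

\bibitem{CGT}
J. Colliander, M. Grillakis and N. Tzirakis, \textit{Tensor products and
correlation estimates with applications to nonlinear Schr\"odinger equations},
Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

\bibitem{DeiftZhou2002}
P. Deift and X. Zhou, \textit{Perturbation theory for infinite-dimensional
integrable systems on the line. A case study}, Acta Math. \textbf{188} (2002),
163--262.

\bibitem{DeiftZhou2003}
P. Deift and X. Zhou, \textit{Long-time asymptotics for solutions of the NLS
equation with initial data in a weighted Sobolev space}, Comm. Pure Appl.
Math. \textbf{56} (2003), 1029--1077.

\bibitem{Delort}
J.-M. Delort, \textit{Existence globale et comportement asymptotique pour
l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en
dimension 1}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 1--61.

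\bibitem{DoddBullough}
R. K. Dodd and R. K. Bullough, \textit{Polynomial conserved densities for the
sine-Gordon equations}, Proc. Roy. Soc. London Ser. A \textbf{352} (1977),
481--503.

\bibitem{GeorgievOzawa}
V. Georgiev and T. Ozawa, \textit{On completeness of modified wave operators
for defocusing NLS}, preprint (2025), arXiv:2509.15921.

\bibitem{GinibreVelo}
J. Ginibre and G. Velo, \textit{On a class of nonlinear Schr\"odinger
equations. II. Scattering theory, general case}, J. Funct. Anal. \textbf{32}
(1979), 33--71.

\bibitem{Glassey}
R. T. Glassey, \textit{On the asymptotic behavior of nonlinear wave
equations}, Trans. Amer. Math. Soc. \textbf{182} (1973), 187--200.

\bibitem{Graf}
G. M. Graf, \textit{Asymptotic completeness for $N$-body short-range quantum
systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{HayashiNaumkin}
N. Hayashi and P. I. Naumkin, \textit{The initial value problem for the cubic
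nonlinear Klein--Gordon equation}, Z. Angew. Math. Phys. \textbf{59} (2008),
1002--1028.

\bibitem{IfrimTataru}
M. Ifrim and D. Tataru, \textit{Global solutions for 1D cubic defocusing
dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), e31.

\bibitem{KawamotoMizutani}
M. Kawamoto and H. Mizutani, \textit{Modified wave operators for the
defocusing cubic nonlinear Schr\"odinger equation in one space dimension with
large scattering data}, preprint, arXiv:2506.01871.

\bibitem{Klainerman}
S. Klainerman, \textit{Global existence of small amplitude solutions to
nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure
Appl. Math. \textbf{38} (1985), 631--641.

\bibitem{KochTataru}
H. Koch and D. Tataru, \textit{Multisolitons for the cubic NLS in 1-d and
their stability}, arXiv:2008.13352.

\bibitem{LindbladSoffer1}
H. Lindblad and A. Soffer, \textit{A remark on long range scattering for the
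nonlinear Klein--Gordon equation}, J. Hyperbolic Differ. Equ. \textbf{2}
(2005), 77--89.

\bibitem{LindbladSoffer2}
H. Lindblad and A. Soffer, \textit{A remark on asymptotic completeness for the
critical nonlinear Klein--Gordon equation}, Lett. Math. Phys. \textbf{73}
(2005), 249--258.

\bibitem{Nakanishi}
K. Nakanishi, \textit{Energy scattering for nonlinear Klein--Gordon and
Schr\"odinger equations in spatial dimensions 1 and 2}, J. Funct. Anal.
\textbf{169} (1999), 201--225.

\bibitem{PlanchonVega}
F. Planchon and L. Vega, \textit{Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 261--290.

\bibitem{Stingo}
A. Stingo, \textit{Global existence and asymptotics for quasi-linear
one-dimensional Klein--Gordon equations with mildly decaying Cauchy data},
Bull. Soc. Math. France \textbf{146} (2018), 155--213.

\bibitem{Visciglia}
N. Visciglia, \textit{On the decay of solutions to a class of defocusing NLS},
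Math. Res. Lett. \textbf{16} (2009), 919--926.

\bibitem{Widman}
K.-O. Widman, \textit{H\"older continuity of solutions of elliptic systems},
Manuscripta Math. \textbf{5} (1971), 299--308.

\bibitem{ZhiberShabat}
A. V. Zhiber and A. B. Shabat, \textit{Klein--Gordon equations with a
nontrivial group}, Soviet Phys. Dokl. \textbf{24} (1979), 607--609.

\end{thebibliography}
\end{document}
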